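\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\Ubb}{\mathbb{U}}
\newcommand{\Bbl}{\mathbb{B}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Ac}{\mathcal{A}}
\newcommand{\Bc}{\mathcal{B}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Gc}{\mathcal{G}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Nc}{\mathcal{N}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\Xf}{\mathfrak{X}}
\newcommand{\mf}{\mathfrak{m}}
\newcommand{\of}{\mathfrak{o}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Sel}{\mathrm{Sel}}
\newcommand{\val}{\mathrm{val}}
\newcommand{\tri}{\mathrm{tri}}
\newcommand{\loc}{\mathrm{loc}}
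\newcommand{\rhobar}{\overline{\rho}}
\newcommand{\hot}{\widehat{\otimes}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}

\title{Potential irreducibility of eigenvarieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine when two irreducible components of the eigenvariety of a definite unitary group, split at $p$, fall into a single irreducible component after a solvable base change. Under a big image hypothesis, and up to a twist of finite order, this happens exactly when they are ordinary for the same $U_p$-operators and have the same monodromy away from $p$. There is no condition on the rank, on the slopes, on the ramification of $p$ or on the residual representation at $p$.
\end{abstract}

\maketitle
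\tableofcontents

\section{Introduction}

Two automorphic forms of finite slope belong to the same $p$-adic family when they lie on a common irreducible component of an eigenvariety. Properties of one then pass to the other by analytic continuation, as in the work of Newton and Thorne on symmetric powers \cite{NT}. One would therefore like to know the irreducible components. Coleman and Mazur \cite{CM} asked whether the eigencurve has finitely many. Positive answers for certain residual representations come from explicit formulas for slopes (\cite{LTXZ}, \cite{Wa}) that are special to $\GL_2(\Q_p)$. In higher rank, Breuil, Hellmann and Schraen described the geometry near crystalline points (\cite{BHS2}, \cite{BHS3}), but we know of no earlier criterion for two distant points to lie on one component. We give such a criterion up to solvable base change.

We use the setting of \cite[\S3]{BHS2}. Thus $F$ is a CM field, unramified at all finite places over its maximal totally real subfield $F^+$, and $G$ is a definite unitary group in $n\geq2$ variables for $F/F^+$, quasi-split at all finite places. We are given a finite set $S$ of places of $F^+$ that split in $F$, containing the set $S_p$ of $p$-adic places, and a tame level $U^p$ which is hyperspecial outside $S$. We are also given a residual representation $\rhobar$ of $\Gal(\overline F/F)$, and we assume:
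\begin{itemize}
\item[(H)] $p\nmid 2n$, the representation $\mathrm{ad}^0\rhobar$ is absolutely irreducible, and $\zeta_p\notin\overline F^{\ker(\mathrm{ad}\,\rhobar)}$.
\end{itemize}
For instance (H) holds if $p\nmid 6n$, if $[F(\zeta_p):F]>n$ and if the projective image of $\rhobar$ lies between $\mathrm{PSL}_n$ and $\mathrm{PGL}_n$ of a finite field.

The points of the eigenvariety $Y=Y(U^p,\rhobar)$ are pairs $(\rho,\delta)$. We normalize $\delta=(\delta_{v,i})$ so that $(\delta_{v,1},\dots,\delta_{v,n})$ is generically the parameter of a triangulation of $\rho_v$. The \emph{type} of an irreducible component consists of the following data (see \S\ref{recol}):
\begin{enumerate}
\item[(a)] for $v\in S_p$, the set of $i<n$ such that $\delta_{v,1}\cdots\delta_{v,i}(\varpi_v)$ is a $p$-adic unit;
\item[(b)] for $v\in S\setminus S_p$, the Jordan type of the monodromy of $\rho_v$ at classical points.
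\end{enumerate}
We call an extension of $F^+$ \emph{admissible} if it is totally real, is a tower of cyclic extensions, and is linearly disjoint from the Galois closure of $\overline F^{\ker\rhobar}(\zeta_p)$. Base change along such an extension maps $Y$ to an eigenvariety over the larger field. Throughout, the level may be shrunk at the places above $S\setminus S_p$.

\begin{theo}\label{main}
Assume {\rm(H)} and let $Y_0$, $Y_1$ be irreducible components of $Y$. The following are equivalent:
\begin{enumerate}
\item[(i)] $Y_0$ and $Y_1$ have the same type;
\item[(ii)] there are a character $\psi$ of finite order and an admissible extension over which the base changes of $Y_0$ and $Y_1\otimes\psi$ lie in one irreducible component.
\end{enumerate}
One can take $\psi=1$ if the determinants of the Galois representations on $Y_0$ and on $Y_1$ lie in one connected family of conjugate self-dual characters unramified outside $S$.
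\end{theo}

An induction gives the following special case.

\begin{coro}
Assume {\rm(H)} and $S=S_p$. Consider finitely many points of $Y$ at which all the $\delta_{v,1}\cdots\delta_{v,i}(\varpi_v)$, $i<n$, have positive valuation. After twists of finite order and an admissible base change they lie in a single irreducible $p$-adic family. The same holds for finitely many ordinary points.
\end{coro}

The theorem does not count the components over $F^+$ itself, and we give no bound for the degree of the extension.

The proof has a local half and a global half. The local half (Theorem \ref{localthm}) shows that two crystalline points of the trianguline variety, of the same weight, of small slope and of the same ordinary type, lie on one component after a finite extension of the $p$-adic field. Earlier results of this kind for crystalline representations concern the minimal regular weight in dimension $2$ \cite{Ki1} and in dimension $3$ \cite{BLL}. The global half is a local-global principle. Recall from \cite{BHS1} that $Y$ embeds in a patched eigenvariety whose components are products of local components and a polydisc. The principle says that base change erases the difference between the two sets of components.

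\begin{theo}[Th. \ref{locglob}]\label{mainlg}
Assume {\rm(H)}. Suppose that $Y_0$ and $Y_1$ map to the same irreducible component of the trianguline variety for each $v\in S_p$, and of the framed deformation space for each $v\in S\setminus S_p$. Then {\rm(ii)} of Theorem \ref{main} holds for a tower of cyclic $p$-extensions in which $S$ splits completely.
\end{theo}

Here is the idea of the local half. A trianguline representation gives a flag in the trivial bundle on the Fargues--Fontaine curve. Once the Galois action is forgotten, two such flags can be joined by a path, using coordinates borrowed from the theory of monopoles \cite{FKMM}. Colmez's theorem that $\overline\Q_p$ is dense in $B_{\rm dR}^+$ then lets us perturb the path into one that is equivariant for an open subgroup of the Galois group. This is a non-abelian relative of a phenomenon found by Coates and Greenberg \cite{CG}.

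For the global half we take a path in the product of the local spaces. Auxiliary primes in the style of \cite{Ra} show that, after base change, the path is global modulo any given power of $p$. Hensel's lemma does not turn this into an exact solution, because the base changes that we use never shrink a dual Selmer group. Instead we keep the dual Selmer group constant while the degree grows, and force the quadratic terms of the remaining equations, which are cup products, to have large rank. Each small ball along the path then meets exactly one component. The extensions are those of Gras and Munnier \cite{GM}. The way we choose them is indebted to the primitive sets of \cite{MN}, to the stable towers of Ozaki \cite{Oz} and to the twisting arguments of \cite{MR}. That quadrics of large rank cut out an integral variety is a familiar principle, see e.g.\ \cite{AH}. No patching is used.

We close the introduction with some notation. The coefficient field $L$ is finite over $\Q_p$, with ring of integers $\Oc$ and residue field $k$. We enlarge it whenever convenient, and ``irreducible'' means geometrically irreducible. We set $\val(p)=1$. We write $\Gc_K$ for an absolute Galois group, $\Ubb$ for the open unit disc and $\Bbl_\epsilon$ for a closed polydisc of radius $\epsilon$. Conventions for class field theory, for Hodge--Tate weights and for the characters $z^{\bf k}$ and $\mathrm{unr}(a)$ are those of \cite{BHS2}.

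\section{Steep points on the trianguline variety}

We prove that local components of the same type merge after a finite extension (Theorem \ref{localthm}, Lemma \ref{tame}).

\subsection{Recollections}\label{tri}

Let $K/\Q_p$ be finite, of residue degree $f$. For a residual representation $\overline r$ of $\Gc_K$, let $U^\square_\tri(\overline r)$ be the set of pairs $(r,\delta)$ where $r$ is a lift of $\overline r$ which is trianguline of regular parameter $\delta$. Its Zariski closure is the trianguline variety $X^\square_\tri(\overline r)$. By \cite[Th.2.6]{BHS1}, $U^\square_\tri(\overline r)$ is Zariski-open in it and smooth of dimension $n^2+[K:\Q_p]\frac{n(n+1)}2$.

The map from $U^\square_\tri(\overline r)$ to the framed deformation space $\Xf^\square_{\overline r}$ is injective on tangent spaces. Indeed, by the construction in \emph{loc.~cit.}\ a tangent vector carries a deformation of the triangulation. This deformation is determined by that of $r$, since there is no nonzero map between two different graded pieces.

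\begin{defi}
Let ${\bf k}=(k_{\tau,i})$ be integers with $k_{\tau,1}>\dots>k_{\tau,n}$. A pair $(r,\delta)$ is \emph{steep of weight ${\bf k}$} if $r$ is crystalline with Hodge--Tate weights ${\bf k}$ and $\delta_i=z^{{\bf k}_i}\mathrm{unr}(\varphi_i)$, where $(\varphi_1,\dots,\varphi_n)$ is a noncritical ordering of the eigenvalues of $\varphi^f$ on $D_{\rm cris}(r)$ with $\val(\varphi_{i+1}/\varphi_i)>f$. Its \emph{ordinary set} is the set of $i<n$ with $\val(\delta_1\cdots\delta_i(\varpi_K))=0$.
\end{defi}

A steep pair is trianguline of regular parameter $\delta$. Its restriction $(r|_{\Gc_{K'}},\delta\circ N_{K'/K})$ to a finite extension is again steep.

\begin{theo}\label{localthm}
Let $x_0$, $x_1$ be steep pairs with the same weight and the same ordinary set $I$. There are a finite extension $K'/K$, a connected reduced affinoid algebra $A$, a continuous homomorphism $r_A:\Gc_{K'}\to\GL_n(A)$ and a parameter $\delta_A$ such that all specializations of $(r_A,\delta_A)$ are steep, and two of them are the restrictions of $x_0$ and $x_1$.
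\end{theo}

For $K'$ large, $r_A$ is congruent to $1$ modulo $p$. Hence, for all sufficiently large $K'$, the restrictions of $x_0$ and $x_1$ lie on the same connected component of $U^\square_\tri({\bf 1})$.

\subsection{Families of bundles on the curve}

We recall the facts on the Fargues--Fontaine curve that we need; see \cite{FF}.

Let $\Xc$ be the adic curve attached to $\Q_p$ and $\mathbb C_p^\flat$, and let $\infty$ be its point with residue field $\mathbb C_p$. It is obtained by gluing, along Frobenius, the two ends of a closed annulus that contains a lift of $\infty$ in its interior. Let $B'$ be the ring of this annulus and $B''$ the ring of one end, so that restriction and $\varphi$ both map $B'$ to $B''$. The ring $B'$ is a strongly noetherian principal ideal domain \cite{Ke}. So for an affinoid $L$-algebra $A$ we can form $\Xc_A=\Xc\times_{\Q_p}\mathrm{Spa}\,A$.

For $c\in A^\times$ let $\Oc(c)$ be the line bundle whose sections are the functions $y$ with $\varphi(y)=cy$. Its cohomology is that of the complex $\varphi-c:B'\hot A\to B''\hot A$.

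The space $\Xc_L$ is the curve attached to $L$. Line bundles on it are classified by their degree, $\Oc(c)$ has degree $[L:\Q_p]\val(c)$, and a subbundle of degree $0$ of a trivial bundle is constant. A nonzero section of a line bundle has finitely many zeros. Their residue fields are untilts of $\mathbb C_p^\flat$, so they have value group $p^{\Q}$ and residue field $\overline{\mathbb F}_p$.

\begin{lemm}\label{coh}
Let $J$ be an ideal of $A$. Call $c\in A^\times$ \emph{effective} if it is $1$ or topologically nilpotent.
\begin{enumerate}
\item[(i)] We have $H^0(\Xc_A,\Oc)=A$. If $c$ is effective, then $H^1(\Xc_A,\Oc(c))=0$ and every section of $\Oc(c)$ over $\Xc_{A/J}$ extends to $\Xc_A$.
\item[(ii)] Consider a sheaf of groups of unipotent triangular matrices in which each entry off the diagonal is zero or ranges freely over some $\Oc(c)$ with $c$ effective. A torsor under it has a section, and every section over $\Xc_{A/J}$ extends to $\Xc_A$.
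\item[(iii)] A bundle that is free on the annulus, with gluing matrix close enough to $1$ in $\GL_n(B''\hot A)$, is trivial.
\end{enumerate}
\end{lemm}
\begin{proof}
(i) The sequence $0\to\Q_p\to B'\xrightarrow{\varphi-1}B''\to0$ is exact and splits as a sequence of Banach spaces. This settles the case $c=1$. For $c$ topologically nilpotent it suffices to show that $\varphi-c$ is surjective with coefficients in any ideal of $A$. We may take the end to be $|p|=|[\varpi]|$. An element $g$ of the target is then a sum $g_++g_-$, where $g_+$ has coefficients in $[\varpi]A_{\rm inf}\langle[\varpi]/p\rangle[1/p]$ and $g_-$ in $A_{\rm inf}\langle p/[\varpi]\rangle[1/p]$. The series
$$\sum_{j\geq1}c^{j-1}\varphi^{-j}(g_-)-\sum_{j\geq0}c^{-j-1}\varphi^j(g_+)$$
converges on the annulus and is a preimage of $g$.

Part (ii) follows from (i) by induction along a central series. Part (iii) follows by successive approximation from a bounded right inverse of $\varphi-1$.
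\end{proof}

We now fix ${\bf k}$ and $I$. The fibre of $\Xc_L$ above $\infty$ is the disjoint union of divisors $D_\tau$ of degree $[L:K]$, indexed by $\tau:K\hookrightarrow L$. Choose $c_0\in L$ of valuation $1/[K:\Q_p]$ and isomorphisms $\Oc(D_\tau)\cong\Oc(c_0)$. To $b\in(A^\times)^n$ we attach
$$a_i:=\prod_{j\leq i}b_j\,c_0^{\sum_\tau k_{\tau,j}},\qquad \Lc_i:=\Oc(b_i^{-1})\big(-\textstyle\sum_\tau k_{\tau,i}D_\tau\big).$$
Then $\Lc_1\otimes\dots\otimes\Lc_i\cong\Oc(a_i^{-1})$, and $a$ determines $b$. Put $I^+=I\cup\{n\}$. We call $a$ \emph{allowed} if at every point of $A$:
$$\val(a_i)>0\ \ (i\notin I^+),\qquad\val(a_i-1)>0\ \ (i\in I^+),\qquad\val(b_{i+1}/b_i)>1\ \ (i<n).$$
We also fix $\omega\in W(\overline{\mathbb F}_p)[[T]]^\times$ with $\varphi(\omega)=(1+T)\omega$. For $i\in I^+$ it gives a trivializing section $\omega_i$ of $\Oc(a_i)$.

Let $N$ be the group of upper unipotent matrices. For $u\in N(B'\hot A)$ let $\Ec(a,u)$ be the bundle equal to $\bigoplus\Oc(b_i^{-1})$ away from $\infty$ and to $u(\bigoplus\Lc_i)$ near $\infty$. It has a flag with graded pieces $\Lc_i$. It only depends on the image of $u$ in $N(B_m\hot A)$, where $B_m=B_{\rm dR}^+/t^m$ and $m$ exceeds all differences of weights.

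Suppose that this image lies in $N(K'\otimes A)$ with $K'/K$ finite. Then $\Ec(a,u)$ is $\Gc_{K'}$-equivariant. Its specializations are the bundles attached to the filtered $\varphi$-modules with Frobenius $\sigma\otimes\mathrm{diag}(b_i)$ whose filtration is the translate by $u$ of the one in which the $i$-th basis vector has degree $-k_{\tau,i}$. These filtrations are exactly the noncritical ones. By \cite[Ch.10]{FF}, such a bundle is trivial if and only if the filtered module is admissible, and its global sections then form the associated crystalline representation.

\subsection{Paths of flags}

We show that flags in the trivial bundle, with no Galois action, can be joined.

For a complete flag $F_\bullet$ in $n$-space, let $Q_i$ and $R_i$ be the Pl\"ucker coordinates of $F_i$ along $e_1\wedge\dots\wedge e_i$ and $e_1\wedge\dots\wedge e_{i-1}\wedge e_{i+1}$. Let $\Omega$ be the open subset of the flag variety where at most one $Q_i$ vanishes. It is the union of the orbits of codimension $\leq1$ of the lower unipotent group $\overline N$. The locus where $Q_j\neq0$ for all $j\neq i$ is $\overline N_i\times\mathbb P^1$, where $\overline N_i\subset\overline N$ is defined by the vanishing of the entry $(i+1,i)$. On this locus $(Q_i:R_i)$ is the second projection, and $R_j/Q_j$ is the entry $(j+1,j)$. Therefore:
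\begin{equation}\label{torsor}
\begin{minipage}{0.85\textwidth}
the map $(Q_i:R_i)_{i<n}$ makes $\Omega$ an $[\overline N,\overline N]$-torsor over the subset of $(\mathbb P^1)^{n-1}$ where at most one $Q_i$ vanishes, and $\det F_i^\vee$ is the pullback of the hyperplane bundle from the $i$-th factor.
\end{minipage}
\end{equation}

A \emph{datum} over $A$ consists of an allowed $a$ and of sections $Q_i,R_i$ of $\Oc(a_i)$, for $i\notin I^+$, such that none of the pairs $(Q_i,R_i)$ and $(Q_i,Q_j)$, $i\neq j$, has a common zero on $\Xc_A$.

\begin{lemm}\label{path}
Any two data over $L$ are the specializations, at two distinct points, of a datum over a connected reduced affinoid algebra.
\end{lemm}
\begin{proof}
Affinoids, and data on them, can be glued at $L$-points. So it suffices to construct a finite chain of families. We use two kinds.

\emph{Varying $a$.} For $y\in\mathbb C_p^\flat$ with $0<|y|<1$ and $c$ a topologically nilpotent unit, the series $\vartheta(c,y)=\sum_{j\in\Z}c^{-j}[y^{p^j}]$ is a section of $\Oc(c)$. At a point of rank one, the valuation of its $j$-th term is a strictly convex function of $j$. So $\vartheta(c,y)$ can only vanish where $\val(c)\in(p-1)p^{\Z}\val([y])$. Hence $\vartheta(c,y)$ and $\vartheta(c',y')$ have no common zero as long as $\val(c)/\val(y)$ and $\val(c')/\val(y')$ differ in $\mathbb R_{>0}/p^{\Z}$.

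The vectors $(\val(a_i))_{i\notin I^+}$ of allowed $a$ are the rational points of an open convex set. Join the two given vectors by a segment. Near each point of it we can choose $y_i,y_i'$ so that $Q_i=\vartheta(a_i,y_i)$ and $R_i=\vartheta(a_i,y'_i)$ define a datum over a product of small closed annuli ($i\notin I^+$) and closed discs around $1$ ($i\in I^+$). We take the discs large enough to contain the two given values. Finitely many such products, each meeting the next, cover the segment. In each of these families we may still multiply the sections by arbitrary constants in $L^\times$.

\emph{Fixing $a$.} It remains to join two data $(Q,R)$ and $(Q',R')$ over $L$ with the same $a$, one of which may be rescaled. All their sections are nonzero, because every section of a line bundle of positive degree has a zero. Let $(g,h)$ be one of the pairs in the definition of a datum and $(g',h')$ its counterpart. For general constants we have $gh'-g'h\neq0$. Consider $(1-s)(Q,R)+s(Q',R')$ over the closed unit disc. A common zero of $(1-s)g+sg'$ and $(1-s)h+sh'$ lies above one of the finitely many zeros $\xi$ of $gh'-g'h$. Above each $\xi$ there is at most one, and it is rational over $k(\xi)$.

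We obtain finitely many bad points of the Berkovich disc over $L$. They differ from $0$ and $1$, and their residue fields embed into untilts of $\mathbb C_p^\flat$. So they are not of type $2$ or $3$, and do not lie on the arc from $0$ to $1$. A connected affinoid subdomain containing this arc and avoiding the bad points carries the required datum.
\end{proof}

\subsection{Proof of the local theorem}

We now prove Theorem \ref{localthm}.

For each of $x_0,x_1$ choose $b_i$ with $b_i^f=\varphi_i$. Then $f\,\val(a_i)=\val(\delta_1\cdots\delta_i(\varpi_K))\geq0$. We may multiply the $b_i$ by roots of unity at the cost of an unramified extension of $K$, so we may assume that $a$ is allowed. Each of the two representations is then the space of sections of a trivial bundle $\Ec(a,u)$ with $u\in N(\overline K\otimes L)$. Let $F_\bullet$ be its flag.

\emph{Step 1: the end points give data.} For $i\in I$ the subbundle $F_i$ has degree $0$ and is constant. In a basis adapted to these subspaces, the flag is a map from the one-dimensional regular scheme $T=\mathrm{Spec}(B'\otimes L)$ to $P/B$, where $P$ is a standard parabolic subgroup. The complement of $\Omega$ has codimension $\geq2$ in $P/B$. By flatness, so does the closed set of $(\xi,g)\in T\times P$ with $gF_\bullet(\xi)\notin\Omega$. The group $P$ is open in an affine space. Specialize its coordinates one at a time to elements of $L$, each time choosing a hyperplane that contains no component of this closed set. The codimension stays $\geq2$, so in the end the set is empty.

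Thus, in a suitable basis, the flag takes values in $\Omega$. Its coordinates $Q_i,R_i$ are sections of $\Oc(a_i)$ and form a datum. After rescaling the basis vectors we have $Q_i=\omega_i$ for $i\in I^+$, and $R_i=0$ for $i\in I$.

\emph{Step 2: a path of flags.} Join the two data over $A$ by Lemma \ref{path}, and let $J$ be the ideal of the two end points. Put $(Q_i,R_i)=(\omega_i,0)$ for $i\in I$. By (\ref{torsor}) and Lemma \ref{coh}(ii), the trivial bundle $\Oc^n$ on $\Xc_A$ has a flag with these coordinates which extends the two given flags. Its graded pieces are identified with the $\Lc_i$, compatibly with the end points.

\emph{Step 3: the path is a modification.} Let $\Nc$ and $\Nc'$ be the sheaves of upper unipotent automorphisms of $\bigoplus\Lc_i$ and $\bigoplus\Oc(b_i^{-1})$. Since ${\bf k}$ is dominant, $\Nc\subset\Nc'$. The splittings $\pi:\bigoplus\Lc_i\to\Oc^n$ of the flag form an $\Nc$-torsor. Consider the isomorphisms $j:\Oc^n\to\bigoplus\Oc(b_i^{-1})$, defined away from $\infty$, such that $j\pi\in\Nc'$ for all local splittings $\pi$. They form an $\Nc'$-torsor, which has a tautological section over $A/J$. The entries of $\Nc'$ are the bundles $\Oc(b_l/b_i)$ with $i<l$, and $b_l/b_i$ is topologically nilpotent. By Lemma \ref{coh}(ii) the section extends to a section $j$ over $A$.

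The annulus is affinoid, so we can choose a splitting $\pi$ on it with any prescribed value over $A/J$. We get $u=j\pi\in N(B'\hot A)$ which lifts the two given matrices, and $j$ identifies $\Oc^n$ with $\Ec(a,u)$.

\emph{Step 4: approximation.} By \cite{Co}, $\overline K$ is dense in $B_m$. Hence there are $u'\in N(\overline K\otimes A)$ arbitrarily close to $u$ in $N(B_m\hot A)$ and equal to $u$ modulo $J$. By the open mapping theorem, $u'$ has a lift close to $u$ in $N(B'\hot A)$. The matrix $u'u^{-1}$ carries a basis of global sections of $\Ec(a,u)$ to a basis of $\Ec(a,u')$ on the annulus whose gluing matrix is close to $1$. By Lemma \ref{coh}(iii), $\Ec(a,u')$ is trivial.

Choose $K'$ with $u'\in N(K'\otimes A)$. The global sections of $\Ec(a,u')$ form a free $A$-module with a continuous action of $\Gc_{K'}$. Its specializations are crystalline, with a noncritical ordering given by powers of the $b_i$, and they are steep because $a$ is allowed. At the end points we recover $x_0$ and $x_1$ up to conjugation. Any two points of $\GL_n$ lie in a connected affinoid, so attaching two families of conjugates finishes the proof.\qed

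\subsection{The places away from $p$}

We record the much easier analogue for $K/\Q_\ell$ with $\ell\neq p$.

\begin{lemm}\label{tame}
Let $r_0,r_1:\Gc_K\to\GL_n(L)$ have monodromy operators of the same Jordan type. For all sufficiently large $K'/K$, their restrictions lie on a common irreducible component of $\Xf^\square_{\bf 1}$.
\end{lemm}
\begin{proof}
After an extension, the representations are given by pairs $(\Phi,N)$ with $\Phi N\Phi^{-1}=qN$, where $q$ and the eigenvalues of $\Phi$ are congruent to $1$. Conjugating in a connected family, we may assume that $N$ is the same for both. Let $h$ be the cocharacter of an $\mathfrak{sl}_2$-triple containing $N$. Write $\Phi=h(q^{1/2})z$, with $q^{1/2}\equiv1$ and $z$ centralizing $N$.

Conjugation by $h(s)$, $|s|\leq1$, contracts $z$ into the centralizer of the triple, a product of general linear groups. There we conjugate $z$ to a triangular element, contract it to a diagonal one, and move it linearly to $1$. Along the way $\Phi-1$ stays topologically nilpotent, so we obtain a connected family of Galois representations. After a further extension it lies in the locus of $\Xf^\square_{\bf 1}$ where inertia is unipotent of the given Jordan type. This locus is smooth of dimension $n^2=\dim\Xf^\square_{\bf 1}$, and the lemma follows.
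\end{proof}

\section{Selmer groups in tame towers}\label{selmer}

We construct base changes that kill obstructions (Proposition \ref{lift}) and that make cup products nondegenerate (Proposition \ref{cup}).

\subsection{Auxiliary primes}\label{aux}

In this section and the next, $p$ is odd, $E$ is any number field and $S$ is a finite set of finite places containing those above $p$. We also write $S$ for the set of places above $S$ in an extension. Let $\mathbf G$ be a smooth affine $\Oc$-group with $\SL_n$ as a closed normal subgroup. Fix $\rhobar:\Gc_{E,S}\to\mathbf G(k)$ and a lift to $\Oc$ of its projection to $\mathbf G/\SL_n$. All lifts of $\rhobar$, local or global, are required to have this projection. Put $M=\mathfrak{sl}_n(k)$ and write $(\cdot)^*$ for the Cartier dual. We assume:
\begin{equation}\label{hyp}
M\text{ is absolutely irreducible, and }\zeta_p\text{ is not in the field cut out by }M.
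\end{equation}
Write $M=M_0\otimes_{k_0}k$, where $M_0$ is a simple $\mathbb F_p[\Gc_E]$-module and $k_0=\mathrm{End}(M_0)$.

Fix also a lift of $\rhobar$ to an Artinian ring $A$ with residue field $k$, and $m$ with $p^mA=0$. Put $\widetilde M=\mathfrak{sl}_n(A)$, so that $M^*\subset\widetilde M^*$. Let $E_1$ be the field cut out by $\widetilde M$ and $\mu_{p^m}$, and let $\Hc\subset\Gc_{E,S}$ be the corresponding subgroup. Set
$$H=H^1(\Gc_{E,S},M_0),\qquad H_0=H^1(\Gal(E_1/E),M_0),\qquad H^*=H^1(\Gc_{E,S},M_0^*).$$
Cohomology classes restrict to homomorphisms on $\Hc$, and so cut out abelian extensions of $E_1$. Let $E_2$ be cut out by $H$, let $E_3$ be cut out by $H^*$ and $H^1(\Gc_{E,S},\widetilde M^*)$, and let $E_4$ be cut out by $H^1(\Gc_{E,S},\mu_{p^m})$.

\begin{lemm}\label{indep}
The fields $E_2,E_3,E_4$ are linearly disjoint over $E_1$. We have $\Gal(E_2/E_1)=\Hom_{k_0}(H/H_0,M_0)$, and $\Gal(E_3/E_1)$ surjects onto $\Hom_{k_0}(H^*,M_0^*)$.
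\end{lemm}
\begin{proof}
By (\ref{hyp}) some $z\in\Gc_E$ acts trivially on $M$ but not on $\mu_p$. Replacing it by $z^{p^j}$, we may assume it acts trivially on $\widetilde M$. It is then central in $\Gal(E_1/E)$ and acts on $M^*$ by a scalar different from $1$. Hence $H^1(\Gal(E_1/E),M_0^*)=0$. So $H^*$, like $H/H_0$, restricts injectively to $\Hc$.

A proper submodule of a power of $M_0$ or $M_0^*$ is killed by a nonzero $k_0$-linear combination of the projections. This gives the last two claims. The Jordan--H\"older factors of the three Galois groups are $M_0$, $M_0^*$ and $\mu_p$ respectively. These are pairwise non-isomorphic, as one sees from $z$ and from dimensions. This gives the first claim.
\end{proof}

A prime $q\notin S$ is \emph{auxiliary} if it splits completely in $E_4$. By Chebotarev's theorem, any element of $\Hc$ that is trivial on $E_4$ is, in any given finite quotient, the Frobenius of infinitely many auxiliary primes. If the Frobenius acts trivially on a module, an unramified class in that module is trivial at $q$ exactly when it vanishes on the Frobenius.

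\begin{lemm}\label{ext}
Let $Q$ be a nonempty finite set of auxiliary primes. There is a cyclic extension of $E$ of degree $p^m$ that is split at $S$, totally ramified at each $q\in Q$ and unramified elsewhere.
\end{lemm}
\begin{proof}
Let $q\in Q$. By Poitou--Tate duality, the obstruction to finding a character $\chi_q:\Gc_{E,S\cup\{q\}}\to\Z/p^m$ that is trivial at $S$ and has prescribed ramification at $q$ is the pairing at $q$ with $H^1(\Gc_{E,S},\mu_{p^m})$. It vanishes. Take $\chi_q$ surjective on inertia and use $\sum_q\chi_q$.
\end{proof}

We say that this extension and its subextension of degree $p$ are \emph{attached to $Q$}. An \emph{$S$-tower} is a finite chain of cyclic $p$-extensions, each split at $S$ and totally ramified at some prime outside $S$. If $E'/E$ is an $S$-tower, then $\Gc_{E',S}\to\Gc_{E,S}$ is surjective. So (\ref{hyp}) and $H_0$ are unchanged over $E'$.

\subsection{Lifting over Artinian rings}

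Let $R_v$ be the local lifting ring at $v\in S$, and $R^{\loc}_E=\hot_{v\in S}R_v$. Let $R^\square_E$ be the $R_E^\loc$-algebra classifying deformations of $\rhobar$ together with a framing at each $v\in S$. Here framings and conjugation are taken in the formal completion of $\SL_n$. For an $S$-tower $E'$, restriction gives compatible maps $R^\loc_{E'}\to R^\loc_E$ and $R^\square_{E'}\to R^\square_E$.

\begin{prop}\label{lift}
Let $A'\to A''$ be a surjection of Artinian local $R^\loc_E$-algebras with residue field $k$, and let $R^\square_E\to A''$ be a map of $R^\loc_E$-algebras. There is an $S$-tower $E'$ such that $R^\square_{E'}\to A''$ lifts to a map of $R^\loc_{E'}$-algebras $R^\square_{E'}\to A'$.
\end{prop}
\begin{proof}
By induction we may assume that the kernel of $A'\to A''$ is isomorphic to $k$. Apply Lemma \ref{indep} with $A=k$. We find a nonempty set $Q$ of auxiliary primes such that no nonzero class in $H^1(\Gc_{E,S},M^*)$ is trivial at $Q$. By Poitou--Tate duality, $H^2(\Gc_{E,S\cup Q},M)$ injects into the sum of the local groups, and $H^1(\Gc_{E,S\cup Q},M)$ surjects onto $\bigoplus_{v\in S}H^1(E_v,M)$.

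The deformation over $A''$ lifts locally at $S$ by hypothesis, and at $Q$ because it is unramified there. So it lifts on $\Gc_{E,S\cup Q}$, and we can adjust the lift and the framings to obtain the prescribed local lifts. Inertia at $Q$ is tame and acts through $M$. It is therefore killed by the extension of degree $p$ attached to $Q$.
\end{proof}

\subsection{Primitive sets}

We show how to raise the degree while controlling the dual Selmer group.

A \emph{Selmer structure} is a family of subspaces $\Lc_v\subset H^1(E_v,M)$, $v\in S$. It defines $\Sel\subset H^1(\Gc_{E,S},M)$ and, using the annihilators of the $\Lc_v$, the dual group $\Sel^\perp\subset H^1(\Gc_{E,S},M^*)$. The Greenberg--Wiles formula reads
\begin{equation}\label{GW}
\Delta:=\dim\Sel-\dim\Sel^\perp=\sum_{v\in S}\big(\dim\Lc_v-h^0(E_v,M)\big)-\sum_{v\mid\infty}h^0(E_v,M).
\end{equation}
The structure makes sense over any $S$-tower, and $\Delta$ is multiplied by the degree. For a set $Q$ of auxiliary primes, a subscript $Q$ denotes the classes that are trivial at $Q$. We call $Q$ \emph{primitive} if evaluation at the Frobenius elements $\Sel\to M^Q$ is surjective.

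\begin{lemm}\label{genus}
Let $Q$ be primitive and let $E'$ be attached to $Q$. Then
$$\dim\Sel^\perp(E')\leq\dim\Sel^\perp+([E':E]-1)\dim\Sel^\perp_Q.$$
If $\Sel^\perp_Q=0$, then restriction identifies $\Sel^\perp$ with $\Sel^\perp(E')$, and every element of $\Sel_Q$ is the corestriction of an element of $\Sel(E')$.
\end{lemm}
\begin{proof}
Let $\sigma$ generate $\Gamma=\Gal(E'/E)$ and put $W=\Sel^\perp(E')$. Since $H^0(E',M^*)=0$, an element of $W^\Gamma$ descends to a class $\xi\in H^1(\Gc_{E,S\cup Q},M^*)$ satisfying the conditions at $S$. Global reciprocity gives $\sum_{q\in Q}\langle a_q,\xi_q\rangle=0$ for all $a\in\Sel$. As $Q$ is primitive, $\xi$ is unramified at $Q$. Hence $W^\Gamma=\Sel^\perp$.

The element $\sigma$ comes from inertia at each $q\in Q$, so it acts trivially on unramified local classes there. Thus $W^\Gamma\cap(\sigma-1)W\subset\Sel^\perp_Q$. In other words, $\sigma$ has $\dim\Sel^\perp$ Jordan blocks on $W$, and at most $\dim\Sel^\perp_Q$ of them have size greater than $1$. This proves all but the last claim.

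For the last claim use Shapiro's lemma and the sequence $0\to M_1\to M[\Gamma]\to M\to0$. Give $M[\Gamma]$ the local conditions that define $\Sel(E')$, and give $M_1$ their preimages. An element of $\Sel_Q$ lifts locally to these conditions at every place of $S\cup Q$. By Poitou--Tate duality it lifts to $\Sel(E')$, provided that the dual Selmer group of $M_1$ vanishes.

The dual conditions on $M_1^*=M^*[\Gamma]/M^*$ are the images of those on $M^*[\Gamma]$. Multiplication by $\sigma-1$ embeds $M_1^*$ in $M^*[\Gamma]$ with quotient $M^*$, so it is injective on global $H^1$. It sends the dual Selmer group of $M_1$ to classes of $W=\Sel^\perp$ that are trivial at $Q$. These classes vanish.
\end{proof}

From now on we fix $J\geq1$ Selmer structures with the same $\Delta>0$, with groups $\Sel_j$ and $\Sel_j^\perp$. ``Primitive'' means primitive for all of them.

\begin{lemm}\label{add}
Let $Q$ be primitive and let $H_0\subset H_1\subset H$ be a $k_0$-subspace with
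$$\dim H_1+(|Q|+1)\dim M+J\leq\Delta.$$
There is $\phi\in\Hom_{k_0}(H/H_1,M_0)$ such that $Q\cup\{q\}$ is primitive for every auxiliary prime $q\notin Q$ whose Frobenius induces $\phi$.
\end{lemm}
\begin{proof}
We need $\phi$ to map each $\Sel_{j,Q}$ onto $M$. The image of $\Sel_{j,Q}$ in $(H/H_1)\otimes k$ has dimension at least $\dim M+J$. Choose the coordinates of $\phi$ one at a time. At each step we need a $k_0$-linear form that is nonzero on each of $J$ subspaces of dimension greater than $J$. Each subspace excludes a proportion at most $2^{-J-1}$ of the forms.
\end{proof}

By Lemma \ref{indep}, the Frobenius of $q$ on $E_3$ can still be chosen freely.

\subsection{Cup products}

Let $H^i_c(E,\cdot)$ be the cohomology of $\Gc_{E,S}$ with compact support at $S$. It is dual to $H^{3-i}(\Gc_{E,S},(\cdot)^*)$, see \cite[\S5]{Ne}. The Lie bracket and the coadjoint action give cup products, which we write $[\cdot\,,\cdot]$. Let $\Bc(E)$ be the image of $H^1_c(E,\widetilde M)$ in $H^1_c(E,M)$.

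\begin{prop}\label{cup}
There is an integer $h$ with the following property. For every $N$ there is an $S$-tower $E'$ such that, for all $j$, we have $\dim\Sel_j^\perp(E')\leq h$, and the bilinear form
$$(a,b)\longmapsto\langle[a,b],\xi\rangle\qquad\text{on }\ \Sel_j(E')\times\Bc(E')$$
has rank at least $N$ for every nonzero $\xi\in\Sel_j^\perp(E')$. This remains true after any extension of the field $k$.
\end{prop}
\begin{proof}
\emph{Step 1: freezing the dual Selmer groups.} Put $h_j=\dim\Sel_j^\perp$ and $s=\lfloor\Delta/(2J\dim M)\rfloor$. Passing to an $S$-tower, we may assume that $s\geq1$ and $\Delta\geq2(\dim H_0+J)$. By Lemmas \ref{indep} and \ref{add} there is a primitive set $Q$ of $Js$ primes with $\dim\Sel^\perp_{j,Q}\leq\max(0,h_j-s)$ for all $j$; we devote $s$ primes to each $j$.

Pass to the extension of degree $p$ attached to $Q$ and apply Lemma \ref{genus}. If $h_j\leq s$, then $h_j$ is unchanged. Otherwise $h_j/\Delta$ drops by at least $(1-1/p)/(4J\dim M)$. After finitely many repetitions all the $h_j$ stay constant, while $\Delta$ is multiplied by $p$ each time. Let $h$ be their maximum. Given $N$, we may now assume that $\Delta$ is as large as we like in terms of $N$, $h$, $J$, $\dim H_0$ and $[k:k_0]$.

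\emph{Step 2: choosing the last set of primes.} Choose subspaces $\Ac_j\subset\Sel_j$ of dimension $N$ that meet $H_0\otimes k$ trivially. Let $H_1\supset H_0$ be the smallest $k_0$-subspace of $H$ such that $H_1\otimes k$ contains all the $\Ac_j$. Then $\dim H_1\leq\dim H_0+JN[k:k_0]$. We construct a nonempty set $Q$ of at most $1+Jh+JNh$ primes, each chosen by Lemma \ref{add} with this $H_1$. Thus $Q$ will be primitive and $\Ac_j\subset\Sel_{j,Q}$. We use the first primes to arrange $\Sel^\perp_{j,Q}=0$ for all $j$.

Fix $j$ and put $U=\Sel_j^\perp$. Represent its elements $k$-linearly by cocycles. Let $V=\widetilde M^*\oplus(M\otimes_kU)$, with the action
$$g(y,x\otimes\xi)=\big(gy+[gx,\xi(g)],\,gx\otimes\xi\big).$$
A tensor $\sum a_i\otimes\xi_i\in H^1(\Gc_{E,S},M)\otimes U$ lifts to $H^1(\Gc_{E,S},V)$ if and only if $\sum[a_i,\xi_i]$ vanishes in $H^2(\Gc_{E,S},\widetilde M^*)$. Let $P_Q\subset\Ac_j\otimes U$ be the subspace of tensors having a lift that is trivial at $Q$. We claim that, if $P_Q\neq0$, one more prime makes it smaller.

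Take $0\neq\sum a_i\otimes\xi_i\in P_Q$ and a cocycle $\epsilon$ lifting it. For $g,g'\in\Hc$, the cocycle relation shows that the value of $\epsilon$ on the commutator $gg'g^{-1}g'^{-1}$ is
$$\sum_i\big([a_i(g'),\xi_i(g)]-[a_i(g),\xi_i(g')]\big).$$
Take $g$ trivial on $E_2$, so that the second term disappears. Our tensor is nonzero in $(H/H_0)\otimes_{k_0}H^*\otimes_{k_0}k$. Expand it in $k_0$-bases of $H/H_0$ and $H^*$, and pick a nonzero coefficient. By Lemma \ref{indep}, we can choose $g'$ and $g$ so that the two corresponding basis vectors take values $x$ and $y$ with $[x,y]\neq0$, while all other basis vectors vanish. We obtain a commutator $\gamma$ with $\epsilon(\gamma)\neq0$.

Now let $g_0\in\Hc$ be trivial on $E_3E_4$ and induce the map $\phi$ of Lemma \ref{add}. The element $g_0\gamma$ has the same properties. Both act trivially on $V$, and $\epsilon$ is nonzero on at least one of them. Let $q$ have that element as Frobenius. Any other lift of our tensor differs from $\epsilon$ by a class from $H^1(\Gc_{E,S},\widetilde M^*)$, and such classes are trivial at $q$. So no lift is trivial at $q$, which proves the claim. We can therefore arrange $P_Q=0$ for every $j$.

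\emph{Step 3: conclusion.} Let $E'$ be the extension of degree $p^m$ attached to $Q$. By Lemma \ref{genus}, $\Sel_j^\perp(E')=U$, and there is $\Ac_j'\subset\Sel_j(E')$ mapping isomorphically to $\Ac_j$ under corestriction. We claim that the cup product
$$\Ac'_j\otimes U\longrightarrow H^2(\Gc_{E',S},\widetilde M^*)$$
is injective. An element of the kernel lifts to $H^1(\Gc_{E',S},V)$. At a prime of $Q$, an unramified class is the restriction of a local class over $E$, and $p^mV=0$. So the corestriction of the lift is trivial at $Q$, and it is unramified outside $S$. Hence the corestriction of our element lies in $P_Q=0$, which proves the claim.

By duality, the annihilator of $\Bc(E')$ in $H^2(\Gc_{E',S},M^*)$ is the kernel of the map to $H^2(\Gc_{E',S},\widetilde M^*)$. Moreover $\langle[a,b],\xi\rangle=\pm\langle b,[a,\xi]\rangle$. So $\Ac'_j\otimes U\to\Bc(E')^\vee$ is injective. This persists under field extension and gives the bound on the rank.
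\end{proof}

\section{Irreducible components of global deformation spaces}

We prove a local-global principle for smooth rigid analytic local conditions (Theorem \ref{globalthm}).

\subsection{An irreducibility criterion}

The point of the next lemma is that the radii do not depend on the number of variables or of equations.

Let $\K$ be a complete algebraically closed extension of $L$, with valuation ring $\of$ and residue field $\kappa$. Let $\lambda\in\of$ with $0<|\lambda|<1$. Let $f=f_0+f_1+f_2+\cdots$ be an $r$-tuple of power series in $D$ variables, decomposed by degree, that converges and is bounded by $1$ on $\lambda\of^D$. The coefficients of $f_i$ are then bounded by $|\lambda|^{-i}$. Put $\beta(a,b)=f_2(a+b)-f_2(a)-f_2(b)$.

\begin{lemm}\label{crit}
Assume that $f_1$ is integral, and let $h$ be the dimension of the cokernel of its reduction $\overline f_1$. Let $\Bc$ be a direct summand of $\of^D$ with $\beta(\of^D,\Bc)\subset\of^r$. Assume that $\xi\circ\overline\beta$ has rank at least $2h^2+3h$ on $\ker\overline f_1\times\overline\Bc$, for every nonzero linear form $\xi$ on $\mathrm{coker}\,\overline f_1$.

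Let $0<|t|\leq|\lambda|^9$, and assume that $f_0$ and $f_1(\Bc)$ lie in $t^3\of^r$. Then there is a lattice $t^3\of^D\subset\Lambda\subset t\of^D$ such that the zero locus of $f$ in the polydisc $\Lambda$ is nonempty and integral of dimension $D-r$.
\end{lemm}
\begin{proof}
Choose a summand $W\subset\of^D$ of rank $r-h$ and a decomposition $\of^r=f_1(W)\oplus\of^h$. Write $f=(f',f'')$ and $\beta=(\beta',\beta'')$ accordingly. The reduction of the summand $\Ac=\ker f_1$ has codimension at most $h$ in $\ker\overline f_1$.

We first find $b_1,\dots,b_{h+1}\in\Bc$ such that $f''_2$ vanishes on their span and $a\mapsto(\beta''(a,b_l))_l$ maps $\Ac$ onto $(\of^h)^{h+1}$. There is nothing to do if $h=0$. Suppose $b_1,\dots,b_l$ are chosen, with $l\leq h$, and let $\Ac_l\subset\Ac$ be the kernel of the corresponding map. On $\overline\Ac_l\times\overline\Bc$ each form $\xi\circ\overline\beta$ has rank at least $2h^2+2h-hl$. Letting $\xi$ vary in $\mathbb P^{h-1}$, we see that the $\overline b$ for which $\overline\beta''(\cdot,\overline b):\overline\Ac_l\to\kappa^h$ is not surjective form a cone of codimension at least $2h^2+h-hl+1$. This exceeds $h+hl$. On the other hand, the equations $f_2''(b)=0$ and $\beta''(b_i,b)=0$, $i\leq l$, define a subvariety of codimension at most $h+hl$ in $\mathbb P(\Bc\otimes\K)$, and its reduction has the same dimension. So a suitable $b_{l+1}$ exists.

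Next choose $a_{il}\in\Ac$, for $i\leq h$ and $l\leq h+1$, such that $\beta''(a_{il},b_{l'})$ is the $i$-th basis vector if $l=l'$, and $0$ otherwise. Substitute into $f$ the vector
$$t\sum_ly_lb_l+t\lambda^3\sum_{i,l}x_{il}a_{il}+t^2\lambda^{-3}w+t^3z,$$
where $x_{il},y_l\in\of$, $w\in W$ and $z\in\of^D$. Let $\Lambda$ be the lattice of all such vectors. We claim that
\begin{equation}\label{model}
t^{-2}\lambda^3f'\equiv f_1(w),\qquad t^{-2}\lambda^{-3}f''\equiv\Big(\sum_lx_{il}y_l\Big)_{i\leq h}\pmod\lambda.
\end{equation}
Indeed, apart from $t^2\lambda^{-3}f_1(w)$, all constant and linear terms are divisible by $t^3$. The terms of degree at least $3$ are divisible by $t^3\lambda^{-3}$. All quadratic terms are divisible by $t^2\lambda^{-2}$. Those involving $w$ or $z$ are divisible by $t^3\lambda^{-5}$, and those involving only $x$ by $t^2\lambda^4$. Those involving only $y$ vanish in $f''$. This proves (\ref{model}).

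The equations $\sum_lx_{il}y_l=0$ define a vector bundle over $\{y\neq0\}$, and $\{y=0\}$ has codimension $h+1$. So they define an irreducible, generically reduced complete intersection, which is therefore integral. Thus the right hand sides of (\ref{model}) form a regular sequence over $\of/\lambda$, with flat quotient and integral fibre over $\kappa$. It follows that the left hand sides define an $\of$-flat algebra with integral reduction, hence an integral affinoid of codimension $r$. This affinoid is the product of a polydisc and of the zero locus of $f$ in $\Lambda$.
\end{proof}

\subsection{The equations of the deformation space}\label{equations}

We keep the notation of \S\ref{selmer} and recall the presentation of $R^\square_E$ over $R_E^\loc$; see \cite[\S4]{Ki2} and \cite[\S2.2]{CHT}.

Put $g=\dim H^1_c(E,M)$ and $r=\dim H^2_c(E,M)$. The Euler characteristic formulas give $r-g=\sum_{v\mid\infty}h^0(E_v,M)$. Write $R^\square_E=P/\mathfrak I$ with $P=R^\loc_E[[x_1,\dots,x_g]]$. The obstruction to lifting the universal framed deformation to $P/\mf_P\mathfrak I$ lies in $H^2_c(E,M)\otimes\mathfrak I/\mf_P\mathfrak I$, and its coordinates generate $\mathfrak I/\mf_P\mathfrak I$. We lift them to an $r$-tuple $f$ of generators of $\mathfrak I$.

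Present each $R_v$ as a quotient of a power series ring over $\Oc$ in $n_v=\dim Z^1(E_v,M)$ variables. Lift $f$ to power series over $\Oc$ in all the variables, and let $\overline f$ be their reduction to $k$. We use three properties.
\begin{enumerate}
\item[(P1)] The linear part of $\overline f$ is the boundary map $\bigoplus_vZ^1(E_v,M)\to H^2_c(E,M)$, extended by zero on $k^g=H^1_c(E,M)$.
\item[(P2)] If $a$ is in the kernel of this linear part and $b\in k^g$, then $\partial_a\partial_b\overline f(0)=\pm[a,b]$. Here $a$ also denotes the underlying class in $H^1(\Gc_{E,S},M)$.
\item[(P3)] For a map $R^\square_E\to A$ with $A$ Artinian, the kernel of $\partial f/\partial x:A^g\to A^r$ is $H^1_c(E,\mathfrak{sl}_n(A))$, compatibly with reduction to $k$.
\end{enumerate}
Property (P1) is the functoriality of the obstruction, applied to $k[\varepsilon]$. For (P2), map $P$ to $k[\varepsilon_1,\varepsilon_2]/(\varepsilon_1^2,\varepsilon_2^2)$ by $\varepsilon_1a+\varepsilon_2b$. The coefficient of $\varepsilon_1\varepsilon_2$ in $f$ is the obstruction to lifting $b$ to the adjoint representation of the first order deformation $a$. That representation is the extension of $M$ by $M$ given by $[a,\cdot\,]$, so the obstruction is the cup product. In (P3) both sides are the module of $R^\loc_E$-derivations of $R^\square_E$ with values in $A$.

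\subsection{The local-global principle}

For $v\in S$ let $\Xf_v$ be the generic fibre of $R_v$. Let $X_v$ be a smooth, connected, separated rigid space with a morphism to $\Xf_v$. We assume that this morphism is injective on tangent spaces, and that each tangent space of $X_v$ contains the coboundaries. For an $S$-tower $E'$ we use a copy of $X_v$ at each place $v'$ above $v$, and put
$$Z_{E'}:=(\mathrm{Spf}\,R^\square_{E'})^{\rm rig}\times_{\prod_{v'}\Xf_v}\prod_{v'}X_v.$$
Restriction gives a map $Z_E\to Z_{E'}$.

\begin{theo}\label{globalthm}
Assume (\ref{hyp}) and
$$\Delta:=\sum_{v\in S}(\dim X_v-\dim M)-\sum_{v\mid\infty}h^0(E_v,M)>0.$$
Let $z_0,z_1\in Z_E(L)$. There are an $S$-tower $E'$ and an irreducible component of $Z_{E'}$, of dimension $[E':E](\Delta+|S|\dim M)$, that contains the images of $z_0$ and $z_1$. No other component contains either image.
\end{theo}
\begin{proof}
The space $Z_E$ is the zero locus of $f$ in the connected space $\prod_vX_v\times\Ubb^g$. Choose a connected quasi-compact open subset $C$ of the latter that contains $z_0$ and $z_1$. We view it as a compact Berkovich space. The order of the choices below matters: everything in Steps 1 and 2 is fixed before any base change.

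\emph{Step 1: charts.} Let $\iota_v:X_v\to\Ubb^{n_v}$ be the map given by the presentation of $R_v$, and put $d_v=\dim X_v$. The tangent spaces of the $X_v$ define a map from $C$ to a product $\mathrm{Gr}$ of Grassmannians. Cover $C$ by finitely many affinoids $C'$ on which, for each $v$, one Pl\"ucker coordinate has maximal absolute value. The corresponding projection $\pi_v:X_v\to\mathbb A^{d_v}$ is \'etale near the image of $C'$.

By the implicit function theorem there are a power $\lambda$ of $p$ and maps $\phi_v:C'\times\Bbl^{d_v}_{|\lambda|}\to X_v$ with $\phi_v(c,0)=c_v$ and $\pi_v\phi_v(c,u)=\pi_v(c_v)+u$. The derivative of $\iota_v\phi_v(c,\cdot)$ at $0$ is integral, and its reduction has as image the reduction of the tangent space. Shrinking $|\lambda|$, we may assume that $|\iota_v\phi_v(c,u)-\iota_v(c_v)|\leq|u|$, and that $\lambda$ is the same for all $C'$ and $v$.

For each $c$, the map $\phi_v(c,\cdot)$ is a section of a separated \'etale map. So for $\epsilon\leq|\lambda|$ it identifies $\Bbl_\epsilon$ with the connected component of $c_v$ in $\iota_v^{-1}(\iota_v(c_v)+\Bbl_\epsilon)$. In particular these balls do not depend on $C'$.

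\emph{Step 2: finitely many Selmer structures.} Choose a normal formal model $\mathcal C$ of $C$ on which the map to $\mathrm{Gr}$ extends. By normality, an open subset of $\mathcal C$ is connected if and only if its generic fibre is. Choose closed points of $\mathcal C$ as follows: the reductions of $z_0$ and $z_1$, a point on each irreducible component of the special fibre, and a point on each nonempty intersection of two components. Enlarging $k$, we may assume they are rational. Every open subset containing these points is connected. Let $w_1,\dots,w_J\in\mathrm{Gr}(k)$ be their images.

Each $w_j$ is a family of subspaces of the $Z^1(E_v,M)$. These are reductions of saturated lattices containing the integral coboundaries, so they contain the coboundaries. Hence $w_j$ defines a Selmer structure, and its invariant (\ref{GW}) is $\Delta$.

\emph{Step 3: an approximate solution.} The elements of $\mf_P$ are uniformly bounded on $C$ by a constant less than $1$. Choose $\nu$ such that those of $\mf_P^\nu$ are bounded by $|\lambda|^{81}$, and put $A=P/\mf_P^\nu$. Apply Proposition \ref{lift} to $A\to A/\mathfrak IA$. We get an $S$-tower, and over it a framed deformation with values in $A$. Over this tower apply Proposition \ref{cup}, with $\widetilde M=\mathfrak{sl}_n(A)$ and the structures $w_j$. Let $h$ be the integer it provides and let $E'$ be the tower it provides for $N=2h^2+4h$.

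We use primes for the objects of \S\ref{equations} over $E'$. The maps from $R^\square_{E'}$ to $P/\mf_P^\nu$ and to $P/\mathfrak I$ agree in the common quotient. So they lift to a single map of $R^\loc_{E'}$-algebras $P'\to P$, which sends $f'$ into $\mf_P^\nu\cap\mathfrak I$. It defines
$$\sigma:C\longrightarrow\prod_{v'}X_v\times\Ubb^{g'}\qquad\text{with}\qquad|f'\circ\sigma|\leq|\lambda|^{81},$$
and $\sigma(z_0),\sigma(z_1)$ are the images of $z_0,z_1$ in $Z_{E'}$.

Using $\phi_v$ at each place above $v$, and translation on $\Ubb^{g'}$, we obtain charts $\Phi:C'\times\Bbl^D_{|\lambda|}\to\prod_{v'}X_v\times\Ubb^{g'}$ centred along $\sigma$. For $c\in C'(\K)$ put $f^c=f'\circ\Phi(c,\cdot)$. It is bounded by $1$, and its linear part is integral. By (P3), a basis of $\Bc(E')$ lifts to vectors in $A^{g'}$ that are killed by $\partial f'/\partial x$. Lift them to $P^{g'}$ and evaluate at $c$. They span a summand $\Bc\subset\of^{g'}$ on which $f^c_1$ is divisible by $\lambda^{81}$.

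The vectors of $\Bc$ have no component along the $X_v$. So for $b\in\Bc$, the value $\beta(a,b)$ is the first derivative along $a$ of the integral power series $\partial_bf'$. It is therefore integral, and its reduction is $\partial_a\partial_b\overline f{}'(0)$. In particular the second derivatives of the charts, over which we have no control, do not contribute to it.

\emph{Step 4: the rank condition along $C$.} For $w\in\mathrm{Gr}(\kappa)$ let $T_w$ be the sum of $\kappa^{g'}$ and of a copy of $w_v$ for each $v'\mid v$. Let $\ell_w:T_w\to\kappa^{r'}$ be the linear part of $\overline f{}'$, and $\beta_w$ its second derivative on $T_w\times\Bc(E')$. Let $U$ be the set of $w$ such that $\ell_w$ has corank at most $h$ and, for every linear form $\xi\neq0$ with $\xi\ell_w=0$, the map
$$(\ell_w,\xi\beta_w):T_w\longrightarrow\kappa^{r'}\oplus(\Bc(E')^\vee\otimes\kappa)$$
has rank at least $r'+2h^2+3h$. The set $U$ is open, since $\xi$ ranges over a projective space. The rank in question is the rank of $\ell_w$ plus the rank of $\xi\beta_w$ on $\ker\ell_w$.

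By (P1), $\ker\ell_{w_j}$ surjects onto $\Sel_j(E')$ and $\mathrm{coker}\,\ell_{w_j}$ is dual to $\Sel_j^\perp(E')$. So (P2) and the choice of $N$ give $w_j\in U$ for all $j$. By Step 2, the set $C_U$ of points of $C$ whose tangent spaces reduce into $U$ is compact and connected, and contains $z_0$ and $z_1$. For every $c\in C_U(\K)$, the tuple $f^c$ satisfies the hypotheses of Lemma \ref{crit}, both for $t=\lambda^9$ and for $t=\lambda^{27}$.

\emph{Step 5: conclusion.} Let $B(c)$ be the image under $\Phi(c,\cdot)$ of the polydisc of radius $|\lambda|^{27}$. With $t=\lambda^{27}$, the lemma shows that $B(c)$ meets $Z_{E'}$. With $t=\lambda^9$, it shows that $B(c)\cap Z_{E',\K}$ lies in an integral affinoid domain of $Z_{E',\K}$ of dimension $D-r'$. An irreducible component of $Z_{E'}$ meets this affinoid in a union of its irreducible components \cite{Con}, and two distinct components meet in a nowhere dense set. Hence exactly one component $Z(c)$ of $Z_{E'}$ meets $B(c)$. Its dimension is $D-r'=[E':E](\Delta+|S|\dim M)$.

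The union of the $B(c)$ is compact, so $Z(c)$ takes finitely many values. For a given component $Z$, the set of $c\in C'\cap C_U$ with $Z(c)=Z$ is the projection of the compact set $\Phi^{-1}(Z)\cap\big((C'\cap C_U)\times\Bbl_{|\lambda|^{27}}\big)$. So it is closed. As $C_U$ is connected, $Z(c)$ is constant. Taking $c=z_0$ and $c=z_1$ finishes the proof.
\end{proof}

\section{Irreducible components of eigenvarieties}

We return to the setting of the introduction and prove Theorems \ref{mainlg} and \ref{main}.

\subsection{Types and base change}\label{recol}

We use the following known facts.
\begin{enumerate}
\item[(E1)] The eigenvariety $Y$ is a reduced closed subspace of the product of the polarized deformation space of $\rhobar$ with the space of parameters $\delta$. It is equidimensional of dimension $n[F^+:\Q]$, and $(\rho_v,\delta_v)\in X^\square_\tri(\rhobar_v)$ for $v\in S_p$ (\cite{Em}, \cite[\S3.1]{BHS2}).
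\item[(E2)] On an irreducible component the weight map is open, and its image is Zariski-open. A point of locally algebraic weight is classical if its weight gaps are large enough in terms of its slopes (\cite{Ch}, \cite[\S7]{BC}). If moreover the weight is algebraic, the point is crystalline and noncritical (\cite[\S3.3]{BHS2}), hence steep for large gaps.
\item[(E3)] At a classical point, $\rho_v$ is a smooth point of $\Xf^\square_{\rhobar_v}$ for $v\nmid p$ (\cite[Th.1.2]{Ca}, \cite[Lem.1.3.2]{BLGGT}).
\end{enumerate}

The type of a component $Y_0$ is well defined. For (a), the functions $\delta_{v,1}\cdots\delta_{v,i}(\varpi_v)$ are bounded by $1$. The ring of such functions on $Y_0$ is compact \cite[Lem.7.2.11]{BC} and has no nontrivial idempotent, so each of its elements is a unit or is topologically nilpotent. For (b), use (E3) and the fact that two smooth points of one component of $\Xf^\square_{\rhobar_v}$ have isomorphic restrictions to inertia \cite[Lem.1.3.4]{BLGGT}.

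For an admissible extension, the map $(\rho,\delta)\mapsto(\rho|_{\Gc_{F'}},\delta\circ\mathrm{Norm})$ sends $Y$ into the eigenvariety $Y'$ of the base changed group, of small enough level above $S\setminus S_p$. By (E1) it is enough to check this on the Zariski-dense set of classical points whose weight gaps are large in terms of their slopes. Their components at $p$ are irreducible principal series, and remain so after base change. The claim then follows from solvable base change \cite{AC} and descent to the unitary group \cite{La}. Base change preserves types and (H).

Let $\Dc$ be the space of residually trivial characters $\psi$ of $\Gc_{F,S}$ with $\psi\psi^c=1$. It is a finite disjoint union of open polydiscs of dimension $[F^+:\Q]$, each containing a character of finite order. Let $\Dc^0$ be its identity component. Twisting by a point of $\Dc$ of finite order preserves the eigenvariety, up to shrinking the level. Since $p\nmid n$, the ratio of the determinants of two deformations of $\rhobar$ is $\psi^n$ for a unique $\psi\in\Dc$. We say that $Y_0$ and $Y_1$ are \emph{aligned} if $\psi\in\Dc^0$ for one, hence every, pair of points of $Y_0$ and $Y_1$. This is the condition in the last sentence of Theorem \ref{main}. It can be achieved by a twist of finite order, and it is preserved by base change.

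\subsection{Proofs of the main theorems}

\begin{theo}\label{locglob}
Assume {\rm(H)}. Let $x_0\in Y_0$ and $x_1\in Y_1$ be classical points. Suppose that their local components lie on the same connected component of $U^\square_\tri(\rhobar_v)$ for $v\in S_p$, and on the same irreducible component of $\Xf^\square_{\rhobar_v}$ for $v\in S\setminus S_p$. Let $\psi\in\Dc$ be of finite order and such that $Y_0$ and $Y_1\otimes\psi$ are aligned. Then, over some $S$-tower, their base changes lie in one irreducible component.
\end{theo}

This implies Theorem \ref{mainlg}, because every component of $Y$ contains classical points that map to $U_\tri^\square(\rhobar_v)$ for all $v\in S_p$.

\begin{proof}
We apply Theorem \ref{globalthm} with $E=F^+$ and with the group $\mathbf G=(\GL_n\times\GL_1)\rtimes\Z/2$ of \cite[\S2.1]{CHT}. Its deformations with fixed multiplier are the polarized deformations of $\rhobar$. We fix the determinant to be that of $x_0$. Condition (\ref{hyp}) follows from (H). By \cite{BC2}, we have $h^0(E_v,M)=n(n-1)/2$ for $v\mid\infty$.

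Since $p\nmid n$, twisting identifies each of $\Xf^\square_{\rhobar_v}$, $X^\square_\tri(\rhobar_v)$ and $U^\square_\tri(\rhobar_v)$ with the product of its part of fixed determinant and the smooth space of residually trivial characters of $\Gc_{E_v}$. Let $z_0$ and $z_1$ be the twists of $x_0$ and $x_1$ with the fixed determinant, equipped with framings.

For $v\in S_p$, their local components lie on one connected component $X_v$ of the part of $U_\tri^\square(\rhobar_v)$ of fixed determinant. Its dimension is $n^2-1+[E_v:\Q_p]\big(\frac{n(n+1)}2-1\big)$. For the other $v\in S$ they lie, by (E3), on one connected component $X_v$ of the smooth locus of $\Xf_v$, of dimension $n^2-1$. These spaces are stable under conjugation, and their tangent maps are injective by \S\ref{tri}. We find
$$\Delta=(n-1)[F^+:\Q]>0.$$
Let $E'$ and $Z\subset Z_{E'}$ be given by Theorem \ref{globalthm}. The extension $E'$ is admissible. We use primes for objects over it.

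Let $\mathcal Z$ be the space of framed polarized deformations over $E'$, of arbitrary determinant, together with points of the trianguline varieties above their local components at $p$. Twisting identifies $Z_{E'}\times\Dc'$ with a Zariski-open subspace of $\mathcal Z$. By (E1), the framed eigenvariety $Y'^\square$, which is the product of $Y'$ with an open polydisc, is closed in $\mathcal Z$. It is equidimensional of dimension
$$n[E':\Q]+[E':E]\,|S|\,(n^2-1)=\dim(Z\times\Dc'^0).$$
It contains the base change of $x_0$, and $Z\times\Dc'^0$ is the only component of $Z_{E'}\times\Dc'$ through that point. So the closure of $Z\times\Dc'^0$ is an irreducible component of $Y'^\square$.

As $Y_0$ and $Y_1\otimes\psi$ are aligned, $x_1\otimes\psi$ is the twist of $z_1$ by a point of $\Dc^0$. Its base change therefore lies on $Z\times\Dc'^0$ and on no other component. The images of $Y_0$ and $Y_1\otimes\psi$ are irreducible and pass through these two points. Hence both lie in the corresponding component of $Y'$.
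\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Types are preserved by twisting and by base change, so (ii) implies (i).

Assume (i), and twist $Y_1$ so that the two components are aligned. We may make an admissible base change and replace $Y_0$ and $Y_1$ by components containing their images. There are admissible extensions with any prescribed Galois completions at $S$, by \cite[Lem.4.1.2]{CHT}.

First choose completions whose norm groups contain no nontrivial root of unity. After this base change the weights on $Y_0$ and $Y_1$ are trivial on roots of unity. So both components lie above the identity component of weight space, in which the algebraic weights are Zariski-dense. By (E2), one algebraic weight lies in both images. Choose points of $Y_0$ and $Y_1$ above it, and neighbourhoods of them on which the slopes are constant. By (E2) again, these neighbourhoods contain points $x_0$ and $x_1$ of one and the same algebraic weight with arbitrarily large gaps. We may thus assume that $x_0$ and $x_1$ are classical, and steep at every $v\in S_p$.

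By (i), they have the same ordinary sets above $p$ and the same Jordan types away from $p$. Theorem \ref{localthm} and Lemma \ref{tame} give local extensions over which $\rhobar$ is trivial and the local components of $x_0$ and $x_1$ satisfy the hypotheses of Theorem \ref{locglob}. The choice of bases does not matter here, because the connected affinoid group of integral invertible matrices acts on the spaces of lifts of the trivial representation. Make an admissible base change realizing these local extensions. Theorem \ref{locglob}, with $\psi=1$, then gives (ii), together with the last assertion of the theorem.
\end{proof}

\end{document}
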